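\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Blow-up for the Zakharov system]{Finite time blow-up at the self-similar rate for the two-dimensional Zakharov system near the ground state}
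\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Zakharov system in two space dimensions for data in the energy space whose mass is at most slightly larger than that of the ground state. No symmetry or spatial decay is assumed. So far, negative energy was known to force finite time blow-up only for radial solutions, and only a lower bound was known for the blow-up rate.

We prove that in this mass range every solution with negative energy blows up in finite time. We also prove that every solution in this range which blows up at a finite time $T$ does so at the self-similar rate $(T-t)^{-1}$, and that this behavior is stable. The proof combines a truncated virial identity, whose errors are controlled on time average (a feature shared with \cite{OT,Mi}), with an adiabatic invariant.
\end{abstract}

\tableofcontents

\section{Introduction}

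We consider the Zakharov system
\begin{equation}\label{Z}\tag{Z}
\begin{cases}
i\pa_t u+\Delta u=nu,\\
\pa_t n+\nabla\cdot v=0,\\
\pa_t v+\nabla(n+|u|^2)=0,
\end{cases}
\qquad (t,x)\in\R\times\R^2,
\end{equation}
where $u$, $n$ and $v$ take values in $\mathbb C$, $\R$ and $\R^2$. It was introduced in \cite{Za} to describe the collapse of Langmuir waves in a plasma. The ion sound speed has been set to one by a scaling which preserves the $L^2$ norm of $u$. The mass and the energy
\[
M=\int|u|^2dx,\qquad H=\int\Big(|\nabla u|^2+n|u|^2+\frac12n^2+\frac12|v|^2\Big)dx
\]
are conserved, and the energy space is $\cH=H^1\times L^2\times (L^2)^2$. Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$, and put $m_Q=\|Q\|_{L^2}^2$. Then $(e^{it}Q,-Q^2,0)$ is a standing wave of \eqref{Z} with zero energy. Our purpose is to describe the blow-up of solutions whose mass is close to $m_Q$.

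Let us review what is known. Glangetas and Merle \cite{GM1,GM2} show that there is no finite time blow-up if $M\le m_Q$. They also construct radial self-similar solutions, with mass arbitrarily close to $m_Q$, for which $\|\nabla u(t)\|_{L^2}$ is of order $(T-t)^{-1}$. Merle \cite{M2} proves that $\|\nabla u(t)\|_{L^2}\ge c(T-t)^{-1}$ for every solution blowing up at time $T$. The computations of Landman, Papanicolaou, Sulem, Sulem and Wang \cite{LPSSW} indicate that the self-similar regime is stable, even under nonradial perturbations. As for sufficient conditions, Merle \cite{M1} shows that radial solutions with $H<0$ blow up in finite or infinite time. Very recently Liu \cite{Liu} excluded the second alternative, for radial data in $H^2\times H^1\times H^1$ in two and three dimensions.

As far as we know, two problems have remained open, even for mass close to $m_Q$. The first is whether negative energy forces finite time blow-up without symmetry; in fact no open set of blow-up data was known. The second is whether Merle's lower bound is the actual blow-up rate. For the cubic nonlinear Schr\"odinger equation, which is the limit of \eqref{Z} at infinite sound speed, the corresponding questions near the ground state were answered by Merle and Rapha\"el (see \cite{MR1,MR2,R}). The stable rate is then the log-log law, which is different.

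For Klein-Gordon equations and systems, Ohta and Todorova \cite{OT} and Miyazaki \cite{Mi} obtain finite time blow-up near standing waves from a truncated virial identity. The main term has a sign by a variational argument, and the truncation error needs to be small only after integration in time. They use radial symmetry to bound that error. We also use a truncated virial identity for \eqref{Z}, with dispersion around the ground state in place of symmetry, and solve both problems for mass close to $m_Q$.

\subsection{Main results}
We denote by $T_{\max}$ the forward maximal time of existence. In the following theorems $\alpha>0$ is a small absolute constant.

\begin{theorem}\label{thm:1}
Every solution of \eqref{Z} in $\cH$ with $M<m_Q+\alpha$ and $H<0$ blows up in finite time, in both time directions.
\end{theorem}

The next two results hold for any value of the energy.

\begin{theorem}\label{thm:2}
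Let $(u,n,v)$ be a solution of \eqref{Z} in $\cH$ with $M<m_Q+\alpha$ and $T=T_{\max}<\infty$. Then there exist $\delta_*>0$ and $x_*\in\R^2$ such that
\begin{equation}\label{rate}
\frac{C^{-1}}{\sqrt{\delta_*}\,(T-t)}\le\|\nabla u(t)\|_{L^2}\le\frac{C}{\sqrt{\delta_*}\,(T-t)}
\end{equation}
for $t$ close to $T$, where $C$ is an absolute constant. The same bounds hold for $\|n(t)\|_{L^2}$. Moreover, for every $r>0$,
\begin{equation}\label{conc}
\liminf_{t\to T}\int_{|x-x_*|<r}|u(t,x)|^2dx\ge(1+\delta_*)m_Q.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:3}
The set of data with $M<m_Q+\alpha$ and $T_{\max}<\infty$ is open in $\cH$, and $T_{\max}$ is continuous on it.
\end{theorem}

\begin{remark}
The Glangetas--Merle solutions with mass below $m_Q+\alpha$ are therefore stable in the following sense: all nearby solutions blow up at a nearby time, at the rate $(T-t)^{-1}$. Also, $(\mu Q,-\mu^2Q^2,0)$ has negative energy for $\mu>1$. Hence every neighborhood of the standing wave contains an open set of data with this behavior.
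\end{remark}

\begin{remark}
For the cubic Schr\"odinger equation near the ground state there are at least two blow-up rates, and the mass concentrated in the stable regime is exactly $m_Q$ \cite{MR2,R}. Theorem \ref{thm:2} shows that \eqref{Z} differs in both respects.
\end{remark}

\begin{remark}
We do not treat large mass, where both problems remain open. Nor do we prove that the rescaled solution converges to a Glangetas--Merle profile.
\end{remark}

\subsection{The key of the proofs}
The starting point is the formal virial identity of \cite{M1},
\begin{equation}\label{virial}
-\frac{d}{dt}\int x\cdot\big(\im(\bar u\nabla u)+nv\big)dx=\|v\|_{L^2}^2-2H.
\end{equation}
We split $u$ into its component along the lowest eigenfunction of $-\Delta+n(t)$ and a remainder. We truncate the weight $x$ only in the terms which are quadratic in the remainders. The resulting error is a small multiple of the energy of the remainders.

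The right side of \eqref{virial} does not control this energy at a fixed time, but it does so on time average. The reason is that, in our decomposition, the remainder of $u$ is driven to leading order only by $\pa_tn=-\nabla\cdot v$. This gives a Riccati inequality. It plays the role of the local virial estimate of Merle and Rapha\"el \cite{MR1}, from whom we also take the idea of the almost monotonicity of the scale. No numerically verified spectral property is needed here.

The rate comes from a second observation. Near the blow-up time, $n$ varies slowly on the time scale of $u$. By the argument of Kato's adiabatic theorem \cite{K1}, the excess over $m_Q$ of the mass in the lowest eigenstate cannot vanish in finite time. This excess determines the speed of the collapse.

\subsection{Notation}
We write $(f,g)=\int f\cdot\bar g$, $\|f\|=\|f\|_{L^2}$ and $H_+=\max(H,0)$. The Schwartz class is denoted by $\cS$. We set
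\begin{gather*}
\|f\|_{\loc}=\|\langle y\rangle^{-2}f\|,\qquad \|f\|_{H^k_*}=\|\langle y\rangle^6f\|_{H^k},\qquad E(f)=\|\nabla f\|^2-\tfrac12\|f\|_{L^4}^4,\\
\Lambda=1+y\cdot\nabla,\qquad L_-=-\Delta+1-Q^2,\qquad L_+=-\Delta+1-3Q^2.
\end{gather*}
Unless stated otherwise, the constants $c$, $C$ and those implicit in $\lesssim$, $\simeq$, $O(\cdot)$ depend neither on $\alpha$ nor on the solution. The symbol $o(1)$ denotes a quantity which tends to zero uniformly as $\alpha\to0$.

\medskip
Section \ref{sec:2} collects the local theory and two spectral lemmas. In section \ref{sec:3} we decompose solutions near the ground state. Section \ref{sec:4} contains the virial estimates, and section \ref{sec:5} the proofs of the main results. The adiabatic invariant is constructed in appendix \ref{app}.

\section{Preliminary}\label{sec:2}

\subsection{Local well-posedness in the energy space}
\begin{proposition}[\cite{BC,GTV}]\label{lwp}
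The system \eqref{Z} is locally well-posed in $\cH$, and $M$ and $H$ are conserved. The time $T_{\max}$ is lower semicontinuous, and on compact time intervals the solution depends continuously on the data. Data in $H^\infty$ give solutions in $H^\infty$. If $T_{\max}<\infty$, then the $\cH$ norm of the solution tends to infinity as $t\to T_{\max}$.
\end{proposition}

We have
\begin{equation}\label{HE}
H=E(u)+\tfrac12\|n+|u|^2\|^2+\tfrac12\|v\|^2.
\end{equation}
By the Gagliardo-Nirenberg inequality, $T_{\max}<\infty$ therefore implies $\|\nabla u(t)\|\to\infty$.

The divergence-free part of $v$ is constant in time and has no effect on $(u,n)$. Removing it is a continuous operation which does not increase $H$. \emph{From now on we assume that $v$ is a gradient field.} A direct computation then gives
\begin{equation}\label{local}
\pa_t|u|^2+2\nabla\cdot\im(\bar u\nabla u)=0,\qquad \pa_tp+\nabla\cdot\sT=0,
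\end{equation}
where $p=\im(\bar u\nabla u)+nv$ and
\[
\sT(u,n,v)=2\re(\nabla u\otimes\nabla\bar u)+v\otimes v+\Big(n|u|^2+\frac{n^2-|v|^2-\Delta|u|^2}{2}\Big)\mathrm{Id}.
\]
If $h$ denotes the integrand of $H$, then
\begin{equation}\label{trace}
\operatorname{tr}\sT=2h-|v|^2-\Delta|u|^2.
\end{equation}

All the functionals that we differentiate below are continuous on open subsets of $\cH$. We compute with $H^\infty$ solutions. By Proposition \ref{lwp}, the resulting differential inequalities hold in integrated form for all solutions in $\cH$, and this is the only form we need.

\subsection{The ground state}
We use the following classical facts. First, $\|\nabla Q\|^2=\frac12\|Q\|_{L^4}^4=m_Q$, and
\begin{equation}\label{GN}
E(f)\ge(1-\|f\|^2/m_Q)\|\nabla f\|^2,
\end{equation}
with equality only for multiples of translates and dilates of $Q$ \cite{W1,Kw}. The choice $f=e^{-|y|^2/2}$ gives $m_Q<4\pi$. Second, if
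\begin{equation}\label{cc}
\limsup\|f_j\|^2\le m_Q,\qquad\|\nabla f_j\|^2=m_Q,\qquad\limsup E(f_j)\le0,
\end{equation}
then $f_j\to Q$ in $H^1$ up to phases and translations (see \cite{MR1,R}). Third, $L_-\ge0$, the kernel of $L_-$ is spanned by $Q$, and that of $L_+$ by $\pa_1Q$, $\pa_2Q$ \cite{W2,Kw}. Finally,
\begin{equation}\label{alg}
L_+\Lambda Q=-2Q,\qquad L_-(yQ)=-2\nabla Q,\qquad L_-(|y|^2Q)=-4\Lambda Q.
\end{equation}

Let $\mathcal D=\{f\in H^1_{\loc}(\R^2):\nabla f\in L^2\}$. The Hardy and Poincar\'e inequalities give
\begin{equation}\label{hardy}
\Big\|\frac{f}{\langle y\rangle\log(2+|y|)}\Big\|\lesssim\|\nabla f\|+|(f,Q)|,\qquad f\in\mathcal D.
\end{equation}
Hence $\mathcal X=\{f\in\mathcal D:(f,Q)=0\}$ is a Hilbert space with norm $\|\nabla f\|$, and $f\mapsto\langle y\rangle^{-2}f$ is compact from $\mathcal X$ to $L^2$.

\begin{lemma}\label{gap}
There is $c>0$ such that $\|\nabla f\|^2-\|Qf\|^2\ge c\|\nabla f\|^2$ for all $f\in\mathcal X$.
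\end{lemma}

\begin{proof}
Denote the left side by $\mathsf q(f)$. We first show that $\mathsf q(f)>0$ if $f\in\mathcal D\setminus\{0\}$ and $(f,Q^2)=0$. Use polar coordinates with $r=e^\tau$, write $f=\sum_kf_k(\tau)e^{ik\theta}$, and put $w(\tau)=r^2Q(r)^2$. Then
\[
\mathsf q(f)=2\pi\sum_k\int_\R\big(|f_k'|^2+k^2|f_k|^2-w|f_k|^2\big)d\tau.
\]
We have $\int w\,d\tau=m_Q/2\pi<2$ and, for $k\ne0$, $2\sup|f_k|^2\le\int(|f_k'|^2+|f_k|^2)d\tau$. So each term with $k\ne0$ is positive unless $f_k=0$.

For $k=0$, note that $Q_r^2-Q^2+Q^4/2$ has derivative $-2Q_r^2/r$ and vanishes at infinity. It is therefore positive, and
\[
-(\log w)''=-2r^2\Delta\log Q=2r^2\big(Q^2-1+Q_r^2/Q^2\big)>w.
\]
Since $\int f_0w\,d\tau=0$, the variance inequality of Brascamp and Lieb \cite[Theorem 4.1]{BL} gives
\[
\int w|f_0|^2d\tau\le\int\frac{w}{-(\log w)''}|f_0'|^2d\tau.
\]
So the term with $k=0$ is also positive unless $f_0=0$.

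Now suppose that $f\in\mathcal X\setminus\{0\}$ and $\mathsf q(f)\le0$. The functions $f$ and $Q$ are orthogonal for $\mathsf q$, and $\mathsf q(Q)<0$. Thus $\mathsf q\le0$ on their span. This span contains a nonzero function orthogonal to $Q^2$, a contradiction. Finally, the supremum of $\|Qf\|/\|\nabla f\|$ on $\mathcal X$ is attained by compactness, so it is less than one.
\end{proof}

We shall use twice the following consequence of finite rank approximation. Let $K$ be a compact operator between Hilbert spaces and let $\e>0$. Then there are finitely many linear functionals $l_j$, which may be taken in any prescribed dense subspace of the dual, such that
\begin{equation}\label{finite}
\|Kf\|^2\le\e\|f\|^2+\sum_j|l_j(f)|^2.
\end{equation}
The next lemma is a form of the RAGE theorem (cf.\ \cite{RS}).

\begin{lemma}\label{rage}
For every $\e>0$ there are $\tau_0>0$ and finitely many $k_j\in\cS\cap Q^\perp$ such that, for all $f\in H^1\cap Q^\perp$,
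\[
\|f\|_{\loc}^2\le\e\|\nabla f\|^2+\sum_j\Big(|(f,k_j)|^2-\frac1{\tau_0}\int_0^{\tau_0}|(f,e^{i\tau L_-}k_j)|^2d\tau\Big).
\]
\end{lemma}

\begin{proof}
The functionals $(\cdot,k)$ with $k\in\cS\cap Q^\perp$ separate the points of $\mathcal X$, so they are dense in its dual. By \eqref{finite}, it suffices to show that for one such $k$ the time average is an arbitrarily small multiple of $\|\nabla f\|^2$ when $\tau_0$ is large.

By Lemma \ref{gap}, the operator $A=(L_--1)^{1/2}$ is well defined in $Q^\perp$, and $\|Af\|\simeq\|\nabla f\|$. Since $|(f,k)|\le C_k\|Af\|$, we have $k=Ak_0$ for some $k_0\in Q^\perp$. On $Q^\perp$, the operator $L_-$ has no eigenvalue in $(-\infty,1]$ by Lemma \ref{gap}. It has none in $(1,\infty)$ by Kato's theorem \cite{K2}, because $Q^2$ decays rapidly. The time average is the quadratic form, evaluated at $Af$, of an operator whose squared Hilbert--Schmidt norm is
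\[
\tau_0^{-2}\int_0^{\tau_0}\!\!\int_0^{\tau_0}|(e^{i(\tau-\tau')L_-}k_0,k_0)|^2d\tau d\tau'.
\]
The spectral measure of $k_0$ has no atoms, so this tends to zero as $\tau_0\to\infty$ by Wiener's theorem.
\end{proof}

\section{Decomposition near the ground state}\label{sec:3}

We work in the open set
\[
\cU=\{(u,n,v):\ M<m_Q+\alpha,\ H<\alpha\|\nabla u\|^2\}.
\]
The solutions in Theorem \ref{thm:1} lie in $\cU$ at all times. Those in Theorem \ref{thm:2} lie in $\cU$ for $t$ close to $T$.

\subsection{The parameters}
Let $(u,n,v)\in\cU$. Then $u\neq 0$. For $\la>0$ and $X\in\R^2$ we put
\begin{equation}\label{scale}
(U,N,V)(y)=(\la u,\la^2n,\la^2v)(X+\la y).
\end{equation}
First take $\la=\sqrt{m_Q}/\|\nabla u\|$. By \eqref{HE} and the compactness of sequences satisfying \eqref{cc}, there are $X$ and $\gamma$ such that
\begin{equation}\label{close}
\|e^{-i\gamma}U-Q\|_{H^1}+\|N+Q^2\|+\|V\|+\la^2|H|=o(1).
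\end{equation}

For $k=0,1,2$, multiplication by an $L^2$ function is bounded from $H^k$ to $H^{k-2}$, and from $H^k_*$ to $H^{k-2}_*$. The operator $L_-+(\cdot,Q)Q$ is an isomorphism between the same spaces, since it is an injective compact perturbation of $1-\Delta$. By perturbation theory and the implicit function theorem, the lowest eigenvalue of $-\Delta+N$ is simple and close to $-1$. This eigenvalue and its positive eigenfunction $\vp\in H^2_*$, normalized by $\|\vp\|^2=m_Q$, depend smoothly on $N\in L^2$.

We now change $\la$ by a factor $1+o(1)$ so that the eigenvalue is exactly $-1$. We then change $X$ by $o(\la)$, using the implicit function theorem, so that $\vp\perp\nabla Q$. Thus
\begin{equation}\label{eigen}
(-\Delta+N+1)\vp=0,\qquad\|\vp\|^2=m_Q,\qquad(\vp,\nabla Q)=0.
\end{equation}
These $\la$ and $X$ are smooth functions of $n$ alone, and \eqref{close} still holds. In particular $\la\|\nabla u\|\simeq\la\|n\|\simeq1$. Perturbing the above isomorphisms gives, for $f\in H^k$ and $k=0,1,2$,
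\begin{equation}\label{res}
\|f\|_{H^k_*}\lesssim\|(-\Delta+N+1)f\|_{H^{k-2}_*}+|(f,\vp)|.
\end{equation}

We define $\gamma$, $a>0$ and $z=z_1+iz_2$ by
\[
U=e^{i\gamma}(a\vp+z),\qquad(z,\vp)=0,
\]
and we set
\[
\delta=a^2-1,\qquad\zeta=N+\vp^2,\qquad q=\vp-Q.
\]
So $(1+\delta)m_Q$ is the mass of $u$ in the lowest eigenstate of $-\Delta+n$. Note that
\begin{equation}\label{nu}
N+|U|^2=\zeta+|z|^2+S,\qquad S=\delta\vp^2+2a\vp z_1.
\end{equation}
We measure the remainders in a strong and a weak sense by
\begin{align*}
\cE^2&=\|\nabla z\|^2+\|\zeta\|^2+\|V\|^2+\la^2|H|,\\
\cW^2&=\|z\|_{\loc}^2+\|Q\zeta\|_{H^{-1}}^2+\|V\|^2.
\end{align*}
By \eqref{close}, the quantities $\cE$, $\delta$, $\|z\|$ and $\|q\|_{H^2_*}$ are $o(1)$.

\begin{lemma}\label{static}
On $\cU$ we have $\cW\lesssim\cE$ and
\begin{gather}
\|q\|_{H^1}\lesssim\|Q\zeta\|_{H^{-1}},\qquad\|q\|_{H^2_*}+\|N+Q^2\|\lesssim\|\zeta\|,\label{q}\\
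\Big\|\frac{z}{\langle y\rangle\log(2+|y|)}\Big\|\lesssim\|\nabla z\|,\label{hz}\\
|(z,Q)|+|(Q\zeta,\Lambda Q)|+|(Q\zeta,\nabla Q)|\lesssim\cE\cW,\label{orth}\\
m_Q\delta+2\la^2H_+\simeq\cE^2,\qquad|\delta|\lesssim\cE^2.\label{energy}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eigen},
\begin{equation}\label{Lq}
L_+q=-Q\zeta-q\zeta+3Qq^2+q^3,\qquad(q,\nabla Q)=0,\qquad2(q,Q)=-\|q\|^2.
\end{equation}
We invert $L_+$ from $H^{-1}$ to $H^1$ and absorb the small terms. This gives the first bound in \eqref{q}. The second follows from $N+Q^2=\zeta-2Qq-q^2$ and the smooth dependence of $\vp$ on $N$.

Next, $|(z,Q)|=|(z,q)|\lesssim\|\zeta\|\|z\|_{\loc}$. Together with \eqref{hardy} this gives \eqref{hz}, the bound $\cW\lesssim\cE$, and the first part of \eqref{orth}. The rest of \eqref{orth} follows by pairing \eqref{Lq} with $\Lambda Q$ and $\nabla Q$ and using \eqref{alg}.

Finally, \eqref{eigen} gives $\frac12\|N\|^2-m_Q=E(\vp)+\frac12\|\zeta\|^2$. Since $z\perp\vp$, it follows that
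\[
m_Q\delta+\la^2H=\|\nabla z\|^2-\|\vp z\|^2+\int\zeta|z|^2+E(\vp)+\tfrac12\|\zeta\|^2+\tfrac12\|V\|^2.
\]
Here $E(\vp)\ge0$ by \eqref{GN}. Also $E(\vp)\lesssim\|q\|_{H^1}^2$, because $Q$ is a critical point of $E+\|\cdot\|^2$. Further,
\begin{equation}\label{cubic}
\int|\zeta||z|^2\lesssim\|\zeta\|\|z\|\|\nabla z\|=o(1)(\|\zeta\|^2+\|\nabla z\|^2).
\end{equation}
Lemma \ref{gap}, applied to the projection of $z$ on $Q^\perp$, and \eqref{q} give $\|\nabla z\|^2-\|\vp z\|^2\simeq\|\nabla z\|^2$. Adding $\la^2|H|$ to both sides, we obtain \eqref{energy}.
\end{proof}

\subsection{The equations}
For a solution in $\cU$ we put
\[
\pa_s=\la^2\pa_t,\qquad b=\la_s/\la,\qquad\xi=X_s/\la.
\]
We also use a frozen frame. Given $t_0$, rescale as in \eqref{scale} with the constants $\la(t_0)$ and $X(t_0)$, and use the time $(t-t_0)/\la(t_0)^2$. A dot denotes the derivative in this time, evaluated at $t_0$. In this frame \eqref{Z} reads
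\begin{equation}\label{frozen}
i\dot U+\Delta U=NU,\qquad\dot N=-\la\nabla\cdot V,\qquad\dot V=-\la\nabla(N+|U|^2).
\end{equation}
The two derivatives are related by $f_s=\dot f+b(k+y\cdot\nabla)f+\xi\cdot\nabla f$, where $k=1$ for $U,\vp,z$ and $k=2$ for $N,V,\zeta$.

\begin{lemma}\label{dyn}
Let $g\in\cS$. For a solution in $\cU$,
\begin{equation}\label{mod}
|b|+|\xi|+\|\dot\vp\|_{H^1_*}+|\pa_s(\zeta,g)|\lesssim\la\|V\|,\qquad|\pa_t\la|+|\pa_tX|\lesssim\cE.
\end{equation}
If moreover $\la<4$ and $k$ is a real Schwartz vector field, then
\begin{align}
\pa_s(z,g)&=(-iL_-z-\dot\vp,g)+O(\cE\cW),\label{e1}\\
\pa_s(z_1+q,g)&=(L_-z_2+b\Lambda Q+\xi\cdot\nabla Q,g)+O(\cE^2),\label{e2}\\
\pa_s(N,g)&=(\la V+Q^2(by+\xi),\nabla g)+O(\la\cE^2),\label{e3}\\
\pa_s\big[\la^{-1}(V,k)\big]&=(\zeta+\delta Q^2+2Qz_1,\nabla\cdot k)+O(\cE\cW).\label{e4}
\end{align}
The constants are uniform for $g$ and $k$ in bounded subsets of $\cS$.
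\end{lemma}

\begin{proof}
Let $e$ be the lowest eigenvalue in the frozen frame, so that $e=-1$ at $t_0$. Differentiating the eigenvalue equation gives
\begin{equation}\label{dphi}
(-\Delta+N-e)\dot\vp=(\dot e-\dot N)\vp,\qquad(\dot\vp,\vp)=0,\qquad m_Q\dot e=(\dot N,\vp^2).
\end{equation}
We have $\|\dot N\|_{H^{-1}}\le\la\|V\|$, and $H^2$ functions are multipliers of $H^{\pm1}$. So \eqref{res} gives $|\dot e|+\|\dot\vp\|_{H^1_*}\lesssim\la\|V\|$. Now $b=\dot e/2$, and $\xi$ is determined by
\[
0=(\vp_s,\nabla Q)=(\dot\vp+b\Lambda\vp+\xi\cdot\nabla\vp,\nabla Q).
\]
Together with $N_s=\nabla\cdot(-\la V+(by+\xi)N)$ and \eqref{q}, this gives \eqref{mod} and \eqref{e3}.

Put $\kappa=(z,\dot\vp)/m_Q$, so that $|\kappa|\lesssim\la\|V\|\|z\|_{\loc}$. Differentiating $m_Qae^{i\gamma}=(U,\vp)$ gives $\dot a=\re\kappa$ and $\dot\gamma=1+\im\kappa/a$. By \eqref{frozen} and \eqref{nu}, the remainders therefore solve
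\begin{equation}\label{rem}
\begin{cases}
i\dot z+\Delta z-(\zeta+\dot\gamma)z=F:=-\vp^2z-ia\dot\vp-i\kappa\vp,\\
\dot\zeta+\la\nabla\cdot V=2\vp\dot\vp,\\
\dot V+\la\nabla(\zeta+|z|^2)=-\la\nabla S.
\end{cases}
\end{equation}
In particular,
\[
z_s+iL_-z+\dot\vp=-i(N+Q^2+\dot\gamma-1)z-(a-1)\dot\vp-\kappa\vp+b\Lambda z+\xi\cdot\nabla z.
\]
Paired with $g$, each term on the right is $O(\cE\cW)$ by Lemma \ref{static} and \eqref{mod}. This is \eqref{e1}. Adding $q_s=\dot\vp+b\Lambda\vp+\xi\cdot\nabla\vp$ to the real part gives \eqref{e2}. Finally, the left side of \eqref{e4} equals $(\zeta+|z|^2+S,\nabla\cdot k)+O(\|V\|^2)$, and \eqref{e4} follows from Lemma \ref{static}.
\end{proof}

The formula $\dot a=\re\kappa$ only gives $|\pa_t\delta|\lesssim\cE^2/\la$. A small correction removes the factor $1/\la$.

\begin{lemma}\label{adiabatic}
There is a continuous function $\tilde\delta$ on $\cU\cap\{\la<4\}$ such that $|\tilde\delta-\delta|\lesssim\la\cE^2$ and, along solutions, $|\pa_t\tilde\delta|\lesssim\cE^2$.
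\end{lemma}

The proof is given in appendix \ref{app}.

\section{Virial estimates}\label{sec:4}

\subsection{Small and moderate scales}
Throughout this subsection the solution lies in $\cU\cap\{\la<4\}$. Up to sign, the linear part of the virial in \eqref{virial} is
\[
B=2(z_2,\Lambda Q)+\la^{-1}(V,yQ^2)=O(\cE/\la).
\]

\begin{proposition}\label{main}
If $\alpha$ is small enough, there is a continuous function $\cJ$ on $\cU\cap\{\la<4\}$ such that
\begin{equation}\label{J}
|\cJ-B|\le\frac{C\cE^2}{\la},\qquad|\cJ|\le\frac{C\cE}{\la},\qquad\pa_t\cJ\ge c\,\frac{\cE^2}{\la^2}-CH_+.
\end{equation}
\end{proposition}

We need four lemmas. The first two show that $\|V\|^2+\la^2H_+$ controls $\cE^2$ on time average.

\begin{lemma}\label{lem:B}
There are $c_1,C_1>0$ such that $B_s\ge c_1\cE^2-4\la^2H_+-C_1\cW^2$.
\end{lemma}

\begin{proof}
We have $L_-\Lambda Q=2Q^2\Lambda Q-2Q$ and $\nabla\cdot(yQ^2)=2Q\Lambda Q$. Since $\dot\vp$ is real, \eqref{e1} and \eqref{e4} give
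\begin{align*}
B_s&=-4(z_1,Q^2\Lambda Q-Q)+2(\zeta+\delta Q^2+2Qz_1,Q\Lambda Q)+O(\cE\cW)\\
&=2m_Q\delta+O(\cE\cW).
\end{align*}
In the second line we used \eqref{orth} and $(Q^3,\Lambda Q)=m_Q$. Now apply \eqref{energy} and Young's inequality.
\end{proof}

\begin{lemma}\label{lem:G}
For every $\e>0$ there is a continuous function $G$ such that
\[
|G|\le C_\e\cE^2/\la,\qquad\cW^2\le G_s+\e\cE^2+C_\e(\|V\|^2+\cE^3).
\]
\end{lemma}

\begin{proof}
Call a quantity \emph{controlled} if the statement holds with that quantity in place of $\cW^2$. Sums and positive multiples of controlled quantities are controlled. So is any quantity which, for every $\e$, is bounded by $\e\cE^2$ plus a controlled quantity. Clearly $\|V\|^2$ is controlled.

Take $k_j$ and $\tau_0$ from Lemma \ref{rage}, and put
\[
c_j(\tau)=(z,e^{i\tau L_-}k_j),\qquad G^1=-\sum_j\int_0^{\tau_0}\Big(1-\frac{\tau}{\tau_0}\Big)|c_j(\tau)|^2d\tau.
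\]
Since $Q^2\in\cS$, the functions $e^{i\tau L_-}k_j$ with $0\le\tau\le\tau_0$ are bounded in $\cS$. By \eqref{e1} and \eqref{mod}, $\pa_sc_j=\pa_\tau c_j+O_\e(\|V\|+\cE^2)$. We integrate by parts in $\tau$. We then apply Lemma \ref{rage} to the projection of $z$ on $Q^\perp$, which has the same $c_j$ and differs from $z$ by $O(\cE^2)Q$. This gives
\[
G^1_s\ge\|z\|_{\loc}^2-\e\cE^2-C_\e\cE(\|V\|+\cE^2).
\]
Hence $\|z\|_{\loc}^2$ is controlled, and so is $\cE\|z\|_{\loc}$.

Next, for a real Schwartz vector field $k$, \eqref{e4} and \eqref{mod} give
\[
\pa_s\big[\la^{-1}(V,k)(\zeta,\nabla\cdot k)\big]=(\zeta,\nabla\cdot k)^2+O_k\big(\cE\|z\|_{\loc}+\|V\|^2+\cE^3\big).
\]
So $(\zeta,\nabla\cdot k)^2$ is controlled. The functions $\nabla\cdot k$ are dense in $L^2$, and $\zeta\mapsto Q\zeta$ is compact from $L^2$ to $H^{-1}$. By \eqref{finite}, $\|Q\zeta\|_{H^{-1}}^2$ is controlled.
\end{proof}

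Without symmetry the center $X$ moves. This produces in the virial identity the product of $\xi$ with the linear part of the momentum,
\[
P=-2(z_2,\nabla Q)-\la^{-1}\int Q^2V\,dy=O(\cE/\la).
\]
The next lemma shows that this product has the favorable sign on time average.

\begin{lemma}\label{lem:P}
For every $\e>0$ there is a continuous function $\Gamma$ such that
\[
|\Gamma|\le C_\e\cE^2/\la,\qquad\xi\cdot P\ge\Gamma_s-C\e\cE^2-C_\e\cE^3.
\]
\end{lemma}

\begin{proof}
Since $L_-\nabla Q=2Q^2\nabla Q$, it follows from \eqref{e1}, \eqref{e4} and \eqref{orth} that
\[
P_s=4(z_1,Q^2\nabla Q)-2(\zeta+\delta Q^2+2Qz_1,Q\nabla Q)+O(\cE^2)=O(\cE^2).
\]
Let $\Pi$ be the orthogonal projection on gradient fields, and let $\mathbf e_1,\mathbf e_2$ be the standard basis. Choose real $g_j\in\cS$ with $\|\nabla g_j-\Pi(Q^2\mathbf e_j)\|\le\e$. The fields $V$ and $yQ^2$ are gradients. By Plancherel's theorem and radial symmetry, $(Q^2\xi,\Pi(Q^2\mathbf e_j))=\frac12\|Q^2\|^2\xi_j=m_Q\xi_j$. Hence \eqref{e3} gives
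\[
\pa_s(N,g_j)=\la\int Q^2V_j\,dy+m_Q\xi_j+O(\e\la\cE)+O_\e(\la\cE^2).
\]
On the other hand, \eqref{e2} and \eqref{alg} give
\[
\pa_s(z_1+q,y_jQ)=-2(z_2,\pa_jQ)-\tfrac12m_Q\xi_j+O(\cE^2).
\]
Put $Y_j=(N+Q^2,g_j)-\la^2(z_1+q,y_jQ)$ and $\omega=m_Q(1+\la^2/2)$. Then $Y=O_\e(\cE)$ and
\[
\omega\xi=\la^2P+Y_s+O(\e\la\cE)+O_\e(\la\cE^2).
\]
Take the scalar product with $P/\omega$ and discard $\la^2|P|^2/\omega\ge0$. The lemma follows with $\Gamma=Y\cdot P/\omega$, because $\Gamma_s=Y_s\cdot P/\omega+O_\e(\cE^3)$.
\end{proof}

We now truncate \eqref{virial}.

\begin{lemma}\label{lem:I}
For every $\e\in(0,1)$ there is a continuous function $\mathcal I$ such that
\[
|\mathcal I-B|\le C_\e\cE^2/\la,\qquad\mathcal I_s\ge\|V\|^2-2\la^2H-(C\e+o(1))\cE^2-C_\e\cE^3.
\]
\end{lemma}

\begin{proof}
Consider the momentum densities of the solution and of the remainders,
\[
p=\im(\bar U\nabla U)+\la^{-1}NV,\qquad\tilde p=\im(\bar z\nabla z)+\la^{-1}\zeta V,
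\]
and put $\sT=\sT(U,N,V)$ and $\tilde\sT=\sT(z,\zeta,V)$. By \eqref{local}, $\dot p+\nabla\cdot\sT=0$. The same computation for \eqref{rem} gives, for a test vector field $\beta$,
\[
\int\beta\cdot\dot{\tilde p}=\int\nabla\beta:\tilde\sT+\mathcal F(\beta),
\]
where
\[
\mathcal F(\beta)=\re\int\bar F\,(2\beta\cdot\nabla z+z\nabla\cdot\beta)+\int\beta\cdot\big(2\la^{-1}\vp\dot\vp V-\zeta\nabla S\big).
\]
By Lemmas \ref{static} and \ref{dyn},
\begin{equation}\label{sources}
\|\langle y\rangle^3F\|+\la^{-1}\|\langle y\rangle^3\vp\dot\vp\|+\|\langle y\rangle^3\nabla S\|\lesssim\cE.
\end{equation}
For the term $z_1\nabla\vp$ we used that $\langle y\rangle^{-2}z$ and $\langle y\rangle^5\nabla\vp$ belong to $H^1\subset L^4$.

Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\theta(y)=\vartheta(\e\log\log|y|)$, extended by zero to $|y|\le1$, and take $\beta=\theta y$. Then $\beta=0$ for $|y|\le1/\e$, the field $y-\beta$ has compact support, and
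\[
|\nabla\beta-\theta\,\mathrm{Id}|\lesssim\e,\qquad|\nabla(\nabla\cdot\beta)|\lesssim\frac{\e}{\langle y\rangle\log(2+|y|)}.
\]
Define
\[
I=-\int y\cdot(p-\tilde p)-\int(y-\beta)\cdot\tilde p.
\]
The first integral converges, since
\[
p-\tilde p=a(\vp\nabla z_2-z_2\nabla\vp)-\la^{-1}\vp^2V.
\]
This formula and Lemma \ref{static} also show that
\[
I=B+O_\e(\cE^2/\la),\qquad\int(p-\tilde p)=P+O(\cE^2/\la).
\]

We differentiate $I$. The weight $y$ is allowed in the first integral by a cutoff argument, using \eqref{sources} and $\sT,\tilde\sT\in L^1$. The motion of the frame contributes $\xi\cdot\int(p-\tilde p)$ from the first term. From the second term it contributes at most $C_\e(|b|+|\xi|)\cE^2/\la\le C_\e\cE^3$. By \eqref{trace} we obtain
\[
I_s=\|V\|^2-2\la^2H+\int\nabla\beta:\tilde\sT+\mathcal F(\beta)+\xi\cdot P+O_\e(\cE^3).
\]
By \eqref{sources} and the support of $\beta$, $|\mathcal F(\beta)|\lesssim\e\cE^2$. Moreover,
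\begin{align*}
\int\nabla\beta:\tilde\sT={}&\int\theta\big(2|\nabla z|^2+\zeta^2+2\zeta|z|^2\big)\\
&+\frac12\int\nabla(\nabla\cdot\beta)\cdot\nabla|z|^2+O(\e\cE^2).
\end{align*}
This is at least $-(C\e+o(1))\cE^2$ by \eqref{hz} and \eqref{cubic}. It remains to put $\mathcal I=I-\Gamma$, with $\Gamma$ from Lemma \ref{lem:P}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Apply Lemma \ref{lem:G} with $\e=c_1/(2C_1)$. By Lemma \ref{lem:B}, there is an absolute constant $K>0$ such that
\[
\pa_s(B+C_1G)\ge\tfrac12c_1\cE^2-4\la^2H_+-K(\|V\|^2+\cE^3).
\]
Next apply Lemma \ref{lem:I} with $\e$ so small that $KC\e\le c_1/8$, and put
\[
\cJ=\frac{B+C_1G+K\mathcal I}{1+K}.
\]
The terms $K\|V\|^2$ cancel. All constants are now fixed. For small $\alpha$ the remaining errors are absorbed, and we get $\cJ_s\ge c\cE^2-C\la^2H_+$. The first two bounds in \eqref{J} follow from those on $B$, $G$ and $\mathcal I$.
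\end{proof}

The sign of $\cJ$ determines the direction in which the scale can move.

\begin{lemma}\label{cross}
Let $H<0$ and $t_1<t_2$, and suppose that $2\le\la\le3$ on $[t_1,t_2]$. If $\la(t_1)=3$ and $\la(t_2)=2$, then $\int_{t_1}^{t_2}\cJ\,dt>0$. If $\la(t_1)=2$ and $\la(t_2)=3$, then $\int_{t_1}^{t_2}\cJ\,dt<0$.
\end{lemma}

\begin{proof}
Let $\Theta\in\cS$ satisfy $\nabla\Theta=yQ^2$. Put $\ell(\la)=\|yQ^2\|^2\log\la+\frac14\|yQ\|^2\la^2$ and
\[
\mathcal L=\ell(\la)-(N+Q^2,\Theta)+\tfrac12\la^2(z_1+q,|y|^2Q)=\ell(\la)+o(1).
\]
By \eqref{e2}, \eqref{e3} and \eqref{alg},
\begin{align*}
\pa_s(N,\Theta)&=\la(V,yQ^2)+b\|yQ^2\|^2+O(\cE^2),\\
\pa_s(z_1+q,|y|^2Q)&=-4(z_2,\Lambda Q)-b\|yQ\|^2+O(\cE^2).
\end{align*}
Hence $\pa_t\mathcal L=-B+O(\cE^2)=-\cJ+O(\cE^2)$. By \eqref{J},
\[
\int_{t_1}^{t_2}\cE^2dt\lesssim|\cJ(t_1)|+|\cJ(t_2)|=o(1).
\]
Therefore $\int_{t_1}^{t_2}\cJ\,dt=\ell(\la(t_1))-\ell(\la(t_2))+o(1)$. Since $\ell(3)>\ell(2)$, the lemma follows for small $\alpha$.
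\end{proof}

\subsection{Large scales}
If $\la$ is bounded from below, the solution is bounded in $\cH$ and a plain cutoff suffices.

\begin{lemma}\label{large}
No solution in $\cU$ with $H<0$ exists on a half-line $[t_0,\infty)$ and satisfies $\la\ge2$ there.
\end{lemma}

\begin{proof}
Suppose that such a solution exists. We use the original variables, and constants may depend on the solution. It is bounded in $\cH$, and $|\pa_tX|\le C$. By \eqref{close}, $\|n\|^2\le m_Q$ and $\la\le|H|^{-1/2}$. So there is $R_0\ge1$ such that, at all times, the mass in $\{|x-X|\le R_0\}$ is at least $m_Q/2$. The mass outside this disc is then less than $m_Q$.

For $R\ge R_0$ let $\chi=1-\psi((x-X)/R)^2$, where $0\le\psi\le1$ is smooth, $\psi(x)=0$ for $|x|\le1$ and $\psi(x)=1$ for $|x|\ge2$. Put
\begin{gather*}
m=\int\chi|u|^2,\qquad P_1=\int\chi\im(\bar u\nabla u),\qquad P_2=\int\chi nv,\\
D=\int\chi\,(x-X)|u|^2,\qquad A=\int\chi\,(x-X)\cdot p,\\
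\mu_R=\int_{R\le|x-X|\le2R}\big(|\nabla u|^2+|u|^2+|u|^4+n^2+|v|^2\big).
\end{gather*}
Then $|A|+|D|\lesssim R$. By \eqref{local} and \eqref{trace}, the derivatives of $m$ and $P_1+P_2$ are $O(\mu_R/R)$, and
\begin{align*}
\pa_tA&=\int\chi(2h-|v|^2)-\pa_tX\cdot(P_1+P_2)+O(\mu_R),\\
\pa_tD&=2P_1-m\,\pa_tX+O(\mu_R).
\end{align*}
So the bounded function $\Phi_R=mA-D\cdot(P_1+P_2)$ satisfies
\[
\pa_t\Phi_R=2m\int\chi h-m\int\chi|v|^2-2P_1\cdot(P_1+P_2)+O(\mu_R).
\]
Since $\|n\|^2\le2m$,
\[
-2P_1\cdot(P_1+P_2)\le\tfrac12|P_2|^2\le m\int\chi|v|^2.
\]
Also $h\ge|\nabla u|^2-\frac12|u|^4$, so \eqref{GN} gives
\[
\int(1-\chi)h\ge E\big(\sqrt{1-\chi}\,u\big)-C\mu_R\ge-C\mu_R.
\]
Thus $\pa_t\Phi_R\le m_QH+C\mu_R$, with $C$ independent of $R$. Sum over $R=2^jR_0$ for $j=1,\dots,J$. The sum of the $\mu_R$ is bounded independently of $J$ and $t$. For large $J$ we obtain a bounded function on $[t_0,\infty)$ whose derivative is at most $-1$, which is impossible.
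\end{proof}

\section{Proof of the main results}\label{sec:5}

We fix $\alpha$ so small that all the preceding results hold and $\cE\le1$ on $\cU$.

\subsection{Proof of Theorem \ref{thm:1}}
\begin{proof}
The system is invariant under $(u,n,v)(t)\mapsto(\bar u,n,-v)(-t)$, so we only consider positive times. Suppose that $T_{\max}=\infty$. The solution stays in $\cU$. On any interval where $\la<4$, \eqref{J} and $\cE^2\ge\la^2|H|$ give
\begin{equation}\label{riccati}
\pa_t\cJ\ge c(\cJ^2+|H|).
\end{equation}
Such an interval has length at most $C|H|^{-1/2}$. Hence $\la\ge4$ at arbitrarily large times. By Lemma \ref{large}, we also have $\la<2$ at arbitrarily large times.

We can therefore find $t_1<t_2\le t_3<t_4$ such that
\[
\la(t_1)=\la(t_4)=3,\qquad\la(t_2)=\la(t_3)=2,
\]
with $\la\le3$ on $[t_1,t_4]$ and $\la\ge2$ on $[t_1,t_2]\cup[t_3,t_4]$. By Lemma \ref{cross}, $\cJ$ is positive somewhere in $[t_1,t_2]$ and negative somewhere in $[t_3,t_4]$. But $\cJ$ is increasing on $[t_1,t_4]$ by \eqref{riccati}. This is a contradiction.
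\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
\begin{proof}
Since $\|\nabla u(t)\|\to\infty$, the solution lies in $\cU$ for $t$ close to $T$, and $\la(t)\to0$. All the estimates below are for $t$ close to $T$. Put
\[
Z=m_Q\tilde\delta+(2H_++1)\la^2.
\]
By \eqref{energy} and Lemma \ref{adiabatic}, $Z\simeq\cE^2+\la^2>0$. By Lemma \ref{adiabatic} and \eqref{mod},
\[
|\pa_tZ|\lesssim\cE^2+(1+H_+)\la\cE\lesssim(1+H_+)Z.
\]
So $\log Z$ is Lipschitz up to $T$, and $Z$ has a positive limit, which we call $m_Q\delta_*$. Since $\la\to0$, we obtain
\begin{equation}\label{limit}
\delta(t)\to\delta_*>0,\qquad\cE(t)^2\simeq\delta_*.
\end{equation}
By \eqref{mod}, $|\pa_t\la|\le C_2\sqrt{\delta_*}$ for an absolute constant $C_2$. Therefore
\begin{equation}\label{upper}
\la(t)\le C_2\sqrt{\delta_*}\,(T-t).
\end{equation}

We turn to the converse bound. By \eqref{J} and \eqref{limit},
\begin{equation}\label{Jlate}
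\pa_t\cJ\gtrsim\delta_*/\la^2\gtrsim\cJ^2.
\end{equation}
The first inequality and \eqref{upper} show that $\cJ(t)\to+\infty$. Since $\cJ$ is finite before $T$, the second one then gives $0<\cJ(t)\lesssim(T-t)^{-1}$. Put $t'=t+\la(t)/(2C_2\sqrt{\delta_*})$. By \eqref{upper}, $t'\le(t+T)/2$. Moreover $\la\le2\la(t)$ on $[t,t']$. Integrating \eqref{Jlate} over this interval, we get
\[
\frac{\sqrt{\delta_*}}{\la(t)}\lesssim\cJ(t')\lesssim\frac1{T-t}.
\]
Thus $\la(t)\simeq\sqrt{\delta_*}(T-t)$. This proves \eqref{rate} and the same bounds for $\|n\|$.

Finally, $X(t)$ has a limit $x_*$ by \eqref{mod}. Let $\phi(x)=\la^{-1}\vp((x-X)/\la)$. Then $\|\phi\|^2=m_Q$ and $|(u,\phi)|^2=(1+\delta)m_Q^2$, while $\phi\to0$ in $L^2(|x-x_*|\ge r)$. The Cauchy--Schwarz inequality on $\{|x-x_*|<r\}$ and \eqref{limit} give \eqref{conc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}
\begin{proof}
Consider a solution with $M<m_Q+\alpha$, energy $H^0$ and blow-up time $T<\infty$. Let $K$ be large in terms of $H^0$ and $\alpha$. We have just seen that $\cJ(t)\to+\infty$. So there is $t_0<T$ at which the solution lies in $\cU\cap\{\la<4\}$ and $\cJ(t_0)>K$. By Proposition \ref{lwp}, the same holds for all solutions with nearby data, and they satisfy $|H|\le|H^0|+1$.

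As long as such a solution stays in $\cU\cap\{\la<4\}$, \eqref{J} gives
\[
\pa_t\cJ\ge c\cJ^2-C(|H^0|+1).
\]
Hence $\cJ\ge K$ and $\pa_t\cJ\ge c\cJ^2/2$. By \eqref{J} again, $\la\lesssim1/K$ and $\|\nabla u\|\gtrsim K$. So the solution cannot leave $\cU\cap\{\la<4\}$, and the differential inequality forces
\[
T_{\max}\le t_0+C/K\le T+C/K.
\]
This proves openness and, since $K$ is arbitrary, the upper semicontinuity of $T_{\max}$. Lower semicontinuity is part of Proposition \ref{lwp}.
\end{proof}

\appendix
\section{Proof of the adiabatic estimate}\label{app}

\begin{proof}[Proof of Lemma \ref{adiabatic}]
We work in a frozen frame, and here dots denote derivatives at all times close to $t_0$. Define a real function $\chi$ by
\[
(-\Delta+N-e)\chi=\dot\vp,\qquad(\chi,\vp)=0.
\]
Put $A_0=(U,\vp)$, $A_1=(U,\chi)$ and
\[
\tilde\delta=m_Q^{-2}\big(|A_0|^2+2\im(\bar A_0A_1)\big)-1.
\]
The time derivative and the Schr\"odinger operator scale in the same way, so $\tilde\delta$ does not depend on the frame. By \eqref{frozen} and \eqref{dphi}, it is a continuous function of $(u,n,v)$.

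We estimate at $t_0$. By \eqref{res} and \eqref{mod}, $\|\chi\|_{H^2_*}\lesssim\la\cE$. Hence $|A_1|=|(z,\chi)|\lesssim\la\cE^2$. Since $|A_0|^2=(1+\delta)m_Q^2$, this proves the first claim.

By \eqref{frozen}, $\ddot N=\la^2\Delta(N+|U|^2)$. By \eqref{nu} and Lemma \ref{static}, it follows that $\|\ddot N\|_{H^{-2}}\lesssim\la^2\cE$. Differentiating \eqref{dphi} and the equation for $\chi$, we get
\begin{align*}
(-\Delta+N+1)\ddot\vp&=2(\dot e-\dot N)\dot\vp+(\ddot e-\ddot N)\vp,&(\ddot\vp,\vp)&=-\|\dot\vp\|^2,\\
(-\Delta+N+1)\dot\chi&=\ddot\vp+(\dot e-\dot N)\chi,&(\dot\chi,\vp)&=-(\chi,\dot\vp).
\end{align*}
In two dimensions the product is bounded from $H^{-1}\times H^1$ and from $H^{-2}\times H^2$ to $H^{-2}$. Pairing the first equation with $\vp$ gives $|\ddot e|\lesssim\la^2\cE$. Two applications of \eqref{res} with $k=0$ then give
\begin{equation}\label{dchi}
\|\ddot\vp\|_{H^0_*}+\|\dot\chi\|_{H^0_*}\lesssim\la^2\cE.
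\end{equation}

Put $d=(U,\dot\vp)=O(\la\cE^2)$. The Schr\"odinger equation gives
\[
\dot A_0=-ieA_0+d,\qquad\dot A_1=-ieA_1-id+(U,\dot\chi).
\]
In the derivative of $|A_0|^2+2\im(\bar A_0A_1)$, the terms $\pm2\re(\bar A_0d)$ cancel. Since $\vp$ and $\dot\chi$ are real, what remains is
\[
2\im(\bar dA_1)+2\im\big(\bar A_0(U,\dot\chi)\big)=2\im(\bar dA_1)+2am_Q(z_2,\dot\chi).
\]
This is $O(\la^2\cE^2)$ by \eqref{dchi} and \eqref{hz}. Dividing by $\la^2$, we obtain $|\pa_t\tilde\delta|\lesssim\cE^2$.
\end{proof}

\end{document}
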